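\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem*{exmps*}{Examples}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Almost Idempotent Completely Positive Maps:\\ The Infinite-Dimensional Case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show, by recursive averaging of an associator, that a unital completely positive map on $B(H)$ which is idempotent up to a small error factors, up to an error of the same order, through an injective $C^*$-algebra. The constants are universal and $H$ is arbitrary. This removes the hypothesis of finite dimensionality from a theorem of Kitaev on quantum channels and from a theorem of Zippin on nearly injective Banach spaces.
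\end{abstract}

\tableofcontents

\section*{Introduction}

The range of an idempotent unital completely positive map $\Phi$ on $B(H)$ need not be closed under multiplication. Choi and Effros \cite{CE} found that it is nevertheless a $C^*$-algebra, for the product $\Phi(xy)$, and that the algebras obtained in this way are exactly the injective ones. Their theorem has a commutative ancestor in the work of Goodner, Nachbin and Kelley \cite{Kel}: a real Banach space which is the range of a norm-one projection in every superspace is isometric to $C(K)$, with $K$ extremally disconnected. In both cases an algebra is produced out of data in which no algebra is visible.

It is an old question how much of this survives when the hypotheses hold only approximately. A Banach space is a $P_\lambda$ space if the projections just mentioned can be found with norm at most $\lambda$, and the classical problem asks whether such a space is isomorphic to a $P_1$ space; see \cite{Zip2}. Amir \cite{Amir} and Isbell and Semadeni \cite{IS} settled the case of a space $C(K)$ with $\lambda<2$. Without an algebra given in advance, Zippin \cite{Zip} showed that a \emph{finite-dimensional} $P_\lambda$ space with $\lambda$ near $1$ is close to $\ell^\infty_n$, uniformly in $n$. The noncommutative question was taken up by Kitaev \cite{Kit}. To a map with $\norm{\Phi^2-\Phi}_\cb\le\eta$, on any Hilbert space, he attached a space with a product that is associative up to $O(\eta)$. He proved that in the \emph{finite-dimensional} case this space is within $O(\eta)$ of a $C^*$-algebra, with universal constants, and deduced that the channel dual to $\Phi$ is approximately a decoding followed by an encoding. His theorem has since been applied to quantum cellular automata \cite{RWW}. Its proof finds projections by the Lefschetz--Hopf theorem and assembles the algebra in finitely many stages, and so leaves the infinite-dimensional case open.

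The perturbation theory of operator algebras does not close this gap. The cohomological criteria of \cite{Joh,RT}, the recent results on Ulam stability \cite{AFT,Nuc}, and those on the Kadison--Kastler problem \cite{KK} all start from a genuine algebra. Here the existence of one is the point at issue. In this article we prove that it exists, with a linear and universal bound, for every almost idempotent unital completely positive map on an injective $C^*$-algebra. The map need not be normal. We obtain Kitaev's factorization of channels for arbitrary Hilbert spaces, and a positive solution of the $P_\lambda$ problem for $\lambda$ near $1$, both for real Banach spaces and for operator systems. We know of no earlier proof of these statements in infinite dimensions.

The method resembles the recursive averaging that Trentinaglia \cite{Tre} applies to connections on proper Lie groupoids, and which has roots in \cite{GKR,HK,Kaz}. There the failure of multiplicativity is measured by a curvature that satisfies a cocycle identity. Integration over the last variable gives an approximate primitive, the primitive is used as a correction, and the process is repeated. We also correct repeatedly, by approximate primitives of the associator, starting from Kitaev's product. The difficulty is that there is no group to integrate over, since the unitary group is part of what has to be constructed. Our primitives come from a positive contraction in a commutant, found by a minimax argument (section~\ref{sec:averaging}). The results are stated in section~\ref{sec:results}, after some background in section~\ref{sec:preliminaries}, and the recursion is carried out in section~\ref{sec:estimates}.

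\section{Preliminaries}\label{sec:preliminaries}

Readers who know the theory of completely bounded maps may go directly to subsection~\ref{sub:problem}.

All $C^*$-algebras are complex and unital, and inclusions and representations preserve the unit. We write UCP for ``unital completely positive.'' A $C^*$-algebra $N\subset B(H)$ is \emph{injective} if there is a UCP projection of $B(H)$ onto $N$. The letter $C$ and the symbol $O(\cdot)$ refer to universal constants, which may change from line to line. ``Small'' means smaller than a universal constant.

A multilinear map between operator spaces is amplified to $n\times n$ matrices by the rule of matrix multiplication, for instance
\[
c(x,y,z)_{ij}=\sum_{k,l}c(x_{ik},y_{kl},z_{lj}),
\]
and $\norm{c}_\cb$ is the supremum of the norms of its amplifications. We use one symbol for a map and all of its amplifications. \emph{Whenever an estimate is stated for contractions, these may be matrices of any size,} so that the estimate concerns a completely bounded norm.

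We shall use the following facts.
\begin{description}
\item[F1.] A UCP map into $B(H)$ has a Stinespring dilation $\Phi=V^*\sigma(\cdot)V$, with $V$ an isometry and $\sigma$ a representation, which can be taken normal if $\Phi$ is normal. For a UCP map on $B(H)$ and operators $S:L\to H$, $T:H\to L$,
\begin{equation}\label{eqn:schwarz}
\norm{\Phi(ST)}^2\le\norm{\Phi(SS^*)}\,\norm{\Phi(T^*T)}.
\end{equation}
Completely bounded maps into $B(H)$ extend to larger operator spaces with the same norm \cite{Pau}.
\item[F2.] A unital self-adjoint map $\varphi$ from an operator system into $B(H)$ is within $2(\norm{\varphi}_\cb-1)$ of a UCP map in the completely bounded norm \cite[Appendix B]{BO}. The same then holds for maps into any injective $C^*$-algebra.
\item[F3.] Let $X$ be an operator space and $N$ a $C^*$-algebra. A completely bounded trilinear map $f:X\times X\times N\to B(L)$ can be written $f(x,y,t)=R(x,y)\pi(t)W$. Here $\pi$ is a representation of $N$ on some $K$, $W:L\to K$ is a contraction, and $R$ is bilinear with values in $B(K,L)$ and $\norm{R}_\cb\le\norm{f}_\cb$. This is the Christensen--Sinclair--Paulsen--Smith theorem \cite{PS,Pau}.
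\item[F4.] In the standard form of a von Neumann algebra, each normal positive functional $\omega$ is given by a vector $\xi_\omega$ of the natural cone, and $\norm{\xi_\omega-\xi_{\omega'}}^2\le\norm{\omega-\omega'}$ \cite{Haa}.
\item[F5.] Suppose that every self-adjoint element of a Banach $*$-algebra has real spectrum, and let $\varrho$ denote the spectral radius. Then $\varrho(x^*x)^{1/2}$ is a $C^*$-seminorm \cite{Ptak}.
\item[F6.] Every $C^*$-algebra $B$ is a subalgebra of an injective one, $I(B)$, such that the identity is the only UCP map of $I(B)$ into itself that fixes $B$ pointwise \cite{Ham}.
\item[F7.] If $\tau$ is a representation of $B$ on $L$ and $T\in B(L)$, there is $T'\in\tau(B)'$ with $\norm{T-T'}\le\norm{[T,\tau(\cdot)]}_\cb$ \cite{Chr}.
\item[F8.] A bounded map between von Neumann algebras is uniquely the sum of a normal and a singular map. Passing to either part preserves complete positivity and does not increase the norm. The range of a normal conditional expectation on $B(H)$ is a direct sum of type I factors \cite{Tom}.
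\end{description}

\subsection{The rectification problem}\label{sub:problem}

A UCP map $\Phi$ of a $C^*$-algebra $N$ into itself is \emph{$\eta$-idempotent} if $\norm{\Phi^2-\Phi}_\cb\le\eta$. Suppose that $\eta$ is small. Following \cite{Kit}, we put
\begin{equation}\label{eqn:P}
P=\tfrac12\Bigl(\id+(2\Phi-\id)\bigl(\id+4(\Phi^2-\Phi)\bigr)^{-1/2}\Bigr),
\end{equation}
where the square root is given by the binomial series. Since $(2\Phi-\id)^2=\id+4(\Phi^2-\Phi)$, the map $P$ is idempotent. It is unital and self-adjoint, it is normal if $\Phi$ is, and $\norm{P-\Phi}_\cb\le C\eta$. Thus
\[
\A=P(N),\qquad x\star y=P(xy)
\]
is a closed operator system with a bilinear product, for which $1$ is a unit and $(x\star y)^*=y^*\star x^*$. The product need not be associative.

\begin{exmps*}
\textit{(a)} If $\eta=0$, then $P=\Phi$ and $(\A,\star)$ is the Choi--Effros algebra.

\textit{(b)} Let $E_1$, $E_2$ be conditional expectations on $N$ with $\norm{E_1E_2-E_2E_1}_\cb\le\eta$. Then $E_1E_2$ is $\eta$-idempotent, and $\A$ stands in for the intersection of the two ranges. This is the use made of Kitaev's theorem in \cite{RWW}.

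\textit{(c)} One cannot hope to reduce the general case to (a) by perturbing $\Phi$, a possibility raised in \cite{Kit}. We claim no priority for the following simple example. Let $\psi_0,\dots,\psi_d\in\mathbb{C}^d$, $d\ge7$, be the unit vectors pointing to the vertices of a regular simplex, and let $q_i$ be the projection onto $\mathbb{C}\psi_i$. The maps
\[
\Upsilon(t)=(\langle t\psi_i,\psi_i\rangle)_i\in\ell^\infty_{d+1},\qquad
\Delta(f)=\tfrac{d}{d+1}\textstyle\sum_i f_iq_i
\]
are UCP, and $\norm{\Upsilon\Delta-\id}_\cb=2/(d+1)$. So $\Phi=\Delta\Upsilon$ is $2/(d+1)$-idempotent. Suppose that $E$ is an idempotent UCP map on $M_d$ with $\norm{E-\Phi}_\cb<1/2$. Then $\norm{\Upsilon E\Delta-\id}<1$, so $E(M_d)$ has dimension at least $d+1$. For a nonzero $2\times2$ matrix $x$ over $E(M_d)$, with block transpose $x^{t}$, we have
\[
\tfrac12\norm{x^t}<\norm{\Phi(x^t)}\le\norm{\Upsilon(x^t)}=\norm{\Upsilon(x)}\le\norm{x}.
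\]
Hence the Choi--Effros algebra $E(M_d)$ contains no copy of $M_2$, and is commutative. Its minimal projections are at least $d+1$ positive matrices of norm one with sum $1$. Their top eigenvectors are mutually orthogonal, which is impossible in $\mathbb{C}^d$.
\end{exmps*}

What can be rectified, if anything, is therefore the algebra.

\begin{prob}\label{prob:algebra}
Let $\Phi$ be an $\eta$-idempotent UCP map on $B(H)$. Is $(\A,\star)$ close to a $C^*$-algebra, with bounds that depend on $\eta$ alone?
\end{prob}

Kitaev's theorem gives a positive answer when $\dim H<\infty$. The corresponding problem in Banach space theory is the following one.

\begin{prob}\label{prob:banach}
Is there $\lambda_0>1$ such that every real $P_\lambda$ space with $\lambda\le\lambda_0$ is isomorphic to a $P_1$ space?
\end{prob}

\section{Statement of main results. Applications}\label{sec:results}

We begin with the solution of Problem~\ref{prob:algebra}, from which everything else will follow.

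\begin{thm}\label{thm:main}
There are constants $\eta_0,C>0$ with the following property. Let $\Phi$ be an $\eta$-idempotent UCP map on an injective $C^*$-algebra $N$, with $\eta\le\eta_0$. Then there is a product $m$ on $\A$ with
\[
\norm{m-\star}_\cb\le C\eta
\]
which, together with the given unit and involution, makes $\A$ into an injective $C^*$-algebra $B$. The norms of $B$ satisfy
\begin{equation}\label{eqn:norms}
(1-C\eta)\norm{x}\le\norm{x}_B\le(1+C\eta)\norm{x}\qquad(x\in M_n(\A),\ n\ge1).
\end{equation}
The product can be chosen invariant under any given finite group of $*$-automorphisms of $N$ that commute with $\Phi$. If $N=B(H)$ and $\Phi$ is normal, it can be chosen so that $B$ is a von Neumann algebra whose weak$^*$ topology is that of $\A$.
\end{thm}

The proof occupies section~\ref{sec:averaging} and most of section~\ref{sec:estimates}. The next result restates the theorem in terms of completely positive maps. For finite-dimensional $H$ it is the factorization theorem of \cite{Kit}.

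\begin{thm}\label{thm:factor}
In the situation of Theorem~\ref{thm:main} there are UCP maps $\Delta:B\to N$ and $\Upsilon:N\to B$ such that
\[
\norm{\Delta\Upsilon-\Phi}_\cb\le C\eta,\qquad\norm{\Upsilon\Delta-\id}_\cb\le C\eta,
\]
and $\Upsilon(\Delta(x)\Delta(y))=m(x,y)+O(\eta)$ for contractions $x,y$ of $B$. If $N=B(H)$ and $\Phi$ is normal, $\Delta$ and $\Upsilon$ can be chosen normal.
\end{thm}

Example (c) showed that $\Phi$ can be far from every idempotent UCP map. The obstruction there is a lack of room, and it disappears if the Hilbert space may be enlarged.

\begin{thm}\label{thm:dilation}
Let $N=B(H)$ in Theorem~\ref{thm:main}. There are an isometry $U:H\to H'$ and a conditional expectation $E$ of $B(H')$ onto a copy of $B$ such that
\[
\norm{\Phi-U^*E(U\,\cdot\,U^*)U}_\cb\le C\eta^{1/2}.
\]
If $\Phi$ is normal, $E$ can be chosen normal, and $B$ is a direct sum of type I factors.
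\end{thm}

Thus the information that an almost idempotent quantum channel preserves is described, in any dimension, by a classical label and a quantum system depending on the label. The last two theorems are proved in subsection~\ref{sub:deducing}.

\subsection{Nearly injective spaces}

\begin{cor}\label{cor:system}
Let the operator system $S\subset B(H)$ be the range of a projection $Q$ with $\norm{Q}_\cb\le1+\varepsilon$, where $\varepsilon$ is small. Then there are an injective $C^*$-algebra $B$ and a unital self-adjoint linear bijection $u:S\to B$ with $\norm{u}_\cb\norm{u^{-1}}_\cb\le1+C\varepsilon$.
\end{cor}

\begin{proof}
After averaging $Q$ with $t\mapsto Q(t^*)^*$ we may assume that it is self-adjoint. By F2 it is within $2\varepsilon$ of a UCP map $\Phi$, which is then $C\varepsilon$-idempotent, and $\norm{P-Q}_\cb\le C\varepsilon$. The map $u=P|_S:S\to\A$ moves contractions by $O(\varepsilon)$. It is onto because $PQ|_\A$ is close to the identity. Now apply Theorem~\ref{thm:main}.
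\end{proof}

A Banach space has no distinguished unit, but one can be supplied by passing to a double cover. This solves Problem~\ref{prob:banach}, with a linear estimate.

\begin{cor}\label{cor:banach}
There are constants $\lambda_0>1$ and $C$ such that every real $P_\lambda$ space $X$ with $\lambda\le\lambda_0$ is within Banach--Mazur distance $1+C(\lambda-1)$ of a $P_1$ space.
\end{cor}

\begin{proof}
Put $\varepsilon=\lambda-1$. Embed $X$ isometrically in a real space $\ell^\infty(\Gamma)$ and let $Q$ be a projection onto $X$ of norm at most $\lambda$. Let $|Q|$ be the positive operator whose coordinate functionals are the moduli of those of $Q$, so that $|Q|f=\sup_{|g|\le f}|Qg|$ for $f\ge0$. If $|g|\le f$, then $|Qg|=|Q(Qg)|\le|Q|^2f$. Hence $|Q|^2-|Q|$ is positive, and
\[
\norm{|Q|^2-|Q|}=\norm{|Q|(|Q|1-1)}\le\varepsilon\lambda,
\]
because $|Q|1-1\le\varepsilon$. With $Q^\pm=\frac12(|Q|\pm Q)$, consider the positive contraction
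\[
\Theta=\lambda^{-1}\begin{pmatrix}Q^+&Q^-\\Q^-&Q^+\end{pmatrix}
\quad\text{on}\quad\ell^\infty(\Gamma\times\{\pm1\}).
\]
It acts as $\lambda^{-1}|Q|$ on functions that are even in the second variable, and as $\lambda^{-1}Q$ on odd ones. Therefore $\norm{\Theta^2-\Theta}\le C\varepsilon$.

Add a point $\infty$ to $\Gamma\times\{\pm1\}$, and let $N$ be the injective algebra of bounded complex functions on the resulting set. Let $\Phi$ be the unital map on $N$ that acts as $\Theta$ on the functions vanishing at $\infty$. It is positive, and since $N$ is commutative it is a $C\varepsilon$-idempotent UCP map. It commutes with the flip of signs. On odd functions \eqref{eqn:P} gives $P=Q$. So $X$ is isometric to the space of odd self-adjoint elements of $\A$.

Choose the product $m$ of Theorem~\ref{thm:main} invariant under the flip. As $\star$ is commutative, commutators of contractions of $B$ are $O(\varepsilon)$. A noncommutative $C^*$-algebra contains an $x$ of norm one with $x^2=0$, and then $\norm{x^*x-xx^*}=1$. Hence $B$ is commutative. Being injective, it has a self-adjoint part which is a $P_1$ space. The odd elements form the range of a contractive projection on that space, so they too form a $P_1$ space. The estimate follows from \eqref{eqn:norms}.
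\end{proof}

Three questions are not answered here. We say nothing about large $\lambda$. We do not treat operator spaces without a unit. Finally, Kitaev's finite-dimensional theorem also covers abstract approximate $C^*$-algebras that do not come from a completely positive map, and we do not extend that part of it.

\section{The averaging operator}\label{sec:averaging}

It suffices to prove Theorem~\ref{thm:main} for $N=B(H)$. Indeed, if $F$ is a UCP projection of $B(H)$ onto $N$, then $\Phi F$ is $\eta$-idempotent. The idempotent attached to it by \eqref{eqn:P} is $PF$, so that $\A$ and $\star$ are unchanged. The finite group will be used only through its action on $(\A,\star)$.

We therefore fix an $\eta$-idempotent UCP map $\Phi$ on $B(H)$, with $\eta$ small, and a dilation
\[
\Phi=V^*\sigma(\cdot)V,\qquad V:H\to H_1,
\]
with $\sigma$ normal if $\Phi$ is. The estimates in the first lemma are essentially those of \cite{Kit}. We include the proof for completeness.

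\begin{lem}\label{lem:basic}
For contractions $x,y,z\in\A$, $t\in B(H)$ and $T\in B(H_1)$,
\begin{align}
P(tx)&=P(t)\star x+O(\eta^{1/2}),\label{eqn:module}\\
P(V^*T\sigma(x)V)&=P(V^*TV)\star x+O(\eta^{1/2}),\label{eqn:dilated}\\
(x\star y)\star z&=x\star(y\star z)+O(\eta).\label{eqn:assoc}
\end{align}
The mirror images of \eqref{eqn:module} and \eqref{eqn:dilated}, with $x$ on the left, also hold. Moreover $\norm{x^*\star x}\ge(1-C\eta)\norm{x}^2$ for every $x\in M_n(\A)$.
\end{lem}

\begin{proof}
Put $d(x)=\sigma(x)V-Vx$. Since $\Phi(x)=x+O(\eta)$ on $\A$,
\begin{equation}\label{eqn:dd}
d(x^*)^*d(y)=\Phi(xy)-xy+O(\eta).
\end{equation}
Call $e=\Phi(xy)-xy$. We have $\Phi(e)=O(\eta)$, and in particular $\Phi(d(x)^*d(x))=O(\eta)$. By \eqref{eqn:schwarz}, $\Phi(V^*Td(x))=O(\eta^{1/2})$, that is,
\[
P(V^*T\sigma(x)V)=P(V^*TVx)+O(\eta^{1/2}).
\]
For $T=\sigma(t)$ this is \eqref{eqn:module}. Applying \eqref{eqn:module} to $t=V^*TV$ then gives \eqref{eqn:dilated}. The mirror images follow by taking adjoints.

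Next, $\Phi(ez)=\Phi(e)z+V^*\sigma(e)d(z)$. We apply $\Phi$ once more and use \eqref{eqn:schwarz}:
\[
\norm{\Phi(ez)}\le\norm{\Phi^2(ee^*)}^{1/2}\norm{\Phi(d(z)^*d(z))}^{1/2}+C\eta.
\]
By \eqref{eqn:dd}, $ee^*\le4d(x^*)^*d(x^*)+C\eta$, so the right-hand side is $O(\eta)$. Thus $(x\star y)\star z=P(xyz)+O(\eta)$. The same holds for $x\star(y\star z)$, by taking adjoints, and \eqref{eqn:assoc} follows. The last claim comes from $\Phi(x^*x)\ge\Phi(x)^*\Phi(x)$.
\end{proof}

By an \emph{$n$-cochain} we mean a completely bounded $n$-linear map from $\A$ to $\A$. It is \emph{normalized} if it vanishes whenever one argument is $1$. The Hochschild coboundaries in degrees two and three are
\begin{align*}
\delta b(x,y,z)&=x\star b(y,z)-b(x\star y,z)+b(x,y\star z)-b(x,y)\star z,\\
\delta c(x,y,z,w)&=x\star c(y,z,w)-c(x\star y,z,w)+c(x,y\star z,w)\\
&\qquad-c(x,y,z\star w)+c(x,y,z)\star w.
\end{align*}
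We write $\delta_m$ for the same expressions formed with another product $m$.

To see what is needed, suppose for a moment that $\A$ is a finite-dimensional $C^*$-algebra and that $\delta c=0$. Then
\begin{equation}\label{eqn:haar}
\hat c(x,y)=-\int c(x,y,h)h^{-1}\,dh,
\end{equation}
integrated over the unitary group, satisfies $\delta\hat c=c$. This is the correction used in \cite[section 3]{Tre}, one degree higher. If $c(x,y,t)=R(x,y)\pi(t)W$ as in F3, then $\hat c=-R\hat W$, where $\hat W=\int\pi(h)Wh^{-1}dh$ is a mean ratio in the sense of that paper. So all we need is a substitute for $\hat W$. It will have the form $(1-p)W$, with $p$ given by the next lemma.

\begin{lem}\label{lem:separation}
Let $\pi$ be a representation of a $C^*$-algebra $N$ on $K$. Let $E$ and $D$ be completely bounded multilinear maps on operator spaces, with values in $B(K,H)$ and $B(H,K)$ respectively. Suppose that the multilinear map
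\[
(\mathbf{x},t,\mathbf{a})\longmapsto E(\mathbf{x})\pi(t)D(\mathbf{a})
\]
has completely bounded norm at most $\gamma$. Then there is $p\in\pi(N)'$ with $0\le p\le1$ such that
\[
\norm{E(\cdot)p}_\cb\le\gamma^{1/2},\qquad\norm{(1-p)D(\cdot)}_\cb\le\gamma^{1/2}.
\]
\end{lem}

\begin{proof}
Let $M=\pi(N)'$ act diagonally on $K^n$, and for $u\in K^n$ let $\omega_u$ be the vector functional that $u$ defines on $M$. Let $\mathcal{U}$ be the set of all $\omega_u$ with $u=E(\mathbf{x})^*\xi$. Here $n$ is arbitrary, $\mathbf{x}$ is a tuple of $n\times n$ contractions, and $\xi$ is a unit vector of $H^n$. Let $\mathcal{V}$ be the set of all $\omega_v$ with $v=D(\mathbf{a})\xi'$, in the same way. Both sets are convex, as one sees by taking direct sums.

Fix such vectors $u$ and $v$. After padding with zeros we may assume that they lie in the same $K^n$. By hypothesis $|\langle\pi(t)v,u\rangle|\le\gamma$ for all contractions $t\in M_n(N)$. The commutant of $M$ on $K^n$ is $M_n(\pi(N)'')$. So, by Kaplansky's density theorem, $|\langle sv,u\rangle|\le\gamma$ for every contraction $s$ in that commutant.

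Let $\xi_u$, $\xi_v$ be the vectors that represent $\omega_u$, $\omega_v$ in the standard form of $M$. The rule $a\xi_u\mapsto au$, $a\in M$, defines an $M$-linear partial isometry $s_u$, which we take to be zero on $(M\xi_u)^\perp$. Define $s_v$ likewise. With $s=s_us_v^*$ we find
\[
\langle\xi_v,\xi_u\rangle=\langle s_u\xi_v,s_u\xi_u\rangle=\langle sv,u\rangle\le\gamma.
\]
If $q\in M$ is the support of the negative part of $\omega_u-\omega_v$, then by F4
\[
\omega_u(q)+\omega_v(1-q)=\tfrac12\bigl(\omega_u(1)+\omega_v(1)-\norm{\omega_u-\omega_v}\bigr)\le\langle\xi_v,\xi_u\rangle\le\gamma.
\]

The function $\omega(p)+\omega'(1-p)$ is affine in $(\omega,\omega')\in\mathcal{U}\times\mathcal{V}$. It is affine and weak$^*$ continuous in $p$ on the compact convex set $\{p\in M:0\le p\le1\}$. By the minimax theorem \cite{Fan}, a single $p$ satisfies $\omega(p)+\omega'(1-p)\le\gamma$ for all $\omega$ and $\omega'$. Since $p^2\le p$ and $(1-p)^2\le1-p$, this gives both inequalities.
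\end{proof}

\begin{prop}\label{prop:primitive}
Let $c$ be a normalized $3$-cochain with $\norm{c}_\cb\le1$. There is a normalized $2$-cochain $\hat c$ such that
\[
\norm{\hat c}_\cb\le2,\qquad\norm{\delta\hat c-c}_\cb\le C\bigl(\eta^{1/2}+\norm{\delta c}_\cb\bigr)^{1/2}.
\]
If $\Phi$ is normal and $c$ is separately weak$^*$ continuous, then so is $\hat c$.
\end{prop}

We call $\hat c$ a \emph{mean} of $c$. It depends on choices, and we make no claim that it is linear in $c$.

\subsection{Proof of Proposition~\ref{prop:primitive}}

Put $\gamma=\eta^{1/2}+\norm{\delta c}_\cb$, which is bounded by a universal constant. By F3,
\begin{equation}\label{eqn:factor}
\sigma\bigl(c(x,y,Pt)\bigr)=R(x,y)\pi(t)W\qquad(x,y\in\A,\ t\in B(H)),
\end{equation}
where $\pi$ represents $B(H)$ on some $K$, $W:H_1\to K$ is a contraction, and $\norm{R}_\cb\le\norm{P}_\cb$. We may assume that $\pi(B(H))WH_1$ spans a dense subspace of $K$. Since $c$ is normalized, it follows that
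\begin{equation}\label{eqn:normalized}
R(1,y)=R(x,1)=0,\qquad R(x,y)W=0.
\end{equation}
For $x,y,z,a\in\A$ define
\begin{align*}
E(x,y,z)&=V^*\bigl[\sigma(x)R(y,z)-R(x\star y,z)+R(x,y\star z)-R(x,y)\pi(z)\bigr],\\
D(a)&=\bigl[\pi(a)W-W\sigma(a)\bigr]V.
\end{align*}

\paragraph*{Step 1.} We claim that for contractions $x,y,z,a\in\A$ and $t\in B(H)$,
\begin{equation}\label{eqn:product}
E(x,y,z)\pi(t)D(a)=O(\gamma).
\end{equation}
By \eqref{eqn:factor}, $E(x,y,z)\pi(t)W=V^*\sigma(G(t))$, where
\[
G(t)=x\,c(y,z,Pt)-c(x\star y,z,Pt)+c(x,y\star z,Pt)-c(x,y,P(zt)).
\]
The left-hand side of \eqref{eqn:product} is therefore $\Phi\bigl(G(ta)-G(t)a\bigr)$. Write $c_0=c(x,y,z)$. By the mirror image of \eqref{eqn:module}, we may replace $P(zt)$ by $z\star Pt$ at the cost of $O(\eta^{1/2})$, so that
\[
P(G(t))=\delta c(x,y,z,Pt)-c_0\star Pt+O(\eta^{1/2})=-c_0\star Pt+O(\gamma).
\]
Using \eqref{eqn:module} twice we obtain
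\begin{align*}
P(G(ta))&=-c_0\star(Pt\star a)+O(\gamma),\\
P(G(t)a)&=-(c_0\star Pt)\star a+O(\gamma).
\end{align*}
The claim follows from \eqref{eqn:assoc} and $\Phi=P+O(\eta)$.

\paragraph*{Step 2.} Lemma~\ref{lem:separation} now gives $p\in\pi(B(H))'$, $0\le p\le1$, with
\begin{equation}\label{eqn:p}
E(x,y,z)p=O(\gamma^{1/2}),\qquad(1-p)D(a)=O(\gamma^{1/2}).
\end{equation}
The second estimate says that $\hat W=(1-p)W$ almost intertwines $\sigma(a)$ and $\pi(a)$ on the range of $V$, as a mean ratio should. In analogy with \eqref{eqn:haar} we set
\[
\hat c(x,y)=-P\bigl(V^*R(x,y)\hat WV\bigr)=P\bigl(V^*R(x,y)pWV\bigr).
\]
The two expressions agree, and $\hat c$ is normalized, by \eqref{eqn:normalized}. Also $\norm{\hat c}_\cb\le\norm{P}_\cb^2\le2$.

By \eqref{eqn:dilated} and its mirror image,
\begin{align*}
x\star\hat c(y,z)&=P\bigl(V^*\sigma(x)R(y,z)pWV\bigr)+O(\eta^{1/2}),\\
\hat c(x,y)\star z&=P\bigl(V^*R(x,y)pW\sigma(z)V\bigr)+O(\eta^{1/2}).
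\end{align*}
We substitute these into $\delta\hat c$, and add and subtract the image under $P$ of
\[
V^*R(x,y)\pi(z)pWV=V^*R(x,y)p\,\pi(z)WV.
\]
This gives
\begin{align*}
\delta\hat c(x,y,z)&=P\bigl(E(x,y,z)pWV\bigr)+P\bigl(V^*R(x,y)pD(z)\bigr)+O(\eta^{1/2})\\
&=P\bigl(V^*R(x,y)D(z)\bigr)+O(\gamma^{1/2}),
\end{align*}
where the second line uses \eqref{eqn:p}. By \eqref{eqn:factor} and \eqref{eqn:normalized},
\[
V^*R(x,y)D(z)=\Phi(c(x,y,z))=c(x,y,z)+O(\eta).
\]
The required estimate is proved.

\paragraph*{Step 3.} Suppose that $\Phi$ is normal and that $c$ is separately weak$^*$ continuous. Then $R(x,y)\pi(t)W$ is separately weak$^*$ continuous in $x$ and $y$, for each $t$. As the ranges of the operators $\pi(t)W$ span a dense subspace, $R$ is separately weak$^*$ continuous on bounded sets. So is $\hat c$, because $P$ is normal. By the Krein--\v{S}mulian theorem the restriction to bounded sets can be dropped. \qed

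\section{Convergence estimates for recursive averaging}\label{sec:estimates}

We keep the notation of section~\ref{sec:averaging}. The \emph{associator} of a product $m$ on $\A$ is
\[
A^m(x,y,z)=m(m(x,y),z)-m(x,m(y,z)),
\]
and we put $r(m)=\norm{A^m}_\cb$. By \eqref{eqn:assoc}, $r(\star)\le C_0\eta$ for a universal constant $C_0$, which we now fix.

\begin{defn}
A bilinear product $m$ on $\A$ is \emph{admissible} if it has the following properties: $1$ is a unit for it; $m(x,y)^*=m(y^*,x^*)$; it is invariant under the given finite group; and $\norm{m-\star}_\cb\le4C_0\eta$. In the normal case we also require it to be separately weak$^*$ continuous.
\end{defn}

\begin{prop}\label{prop:step}
Let $\eta$ be small. For each admissible $m$ there is a product $\hat m$, with all the properties of an admissible product except possibly the bound on $\norm{\hat m-\star}_\cb$, such that
\[
\norm{\hat m-m}_\cb\le2r(m),\qquad r(\hat m)\le C\eta^{1/4}r(m)\le\tfrac12r(m).
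\]
\end{prop}

\begin{proof}
Write $A=A^m$ and $r=r(m)$. Then $r\le C\eta$, and we may assume $r>0$. The cochain $A$ is normalized. It satisfies $\delta_mA=0$, as the associator of any bilinear product does: on expanding, the ten terms cancel in pairs. Hence $\norm{\delta A}_\cb\le C\eta r$. Proposition~\ref{prop:primitive}, applied to $A/r$, gives a normalized $2$-cochain $b$ with
\begin{equation}\label{eqn:b}
\norm{b}_\cb\le2r,\qquad\norm{\delta b-A}_\cb\le C\eta^{1/4}r.
\end{equation}

For a cochain $f$ put $f^\sharp(x_1,\dots,x_n)=f(x_n^*,\dots,x_1^*)^*$. This operation preserves norms, and $A^\sharp=-A$, $(\delta b)^\sharp=-\delta(b^\sharp)$. So \eqref{eqn:b} still holds for $\frac12(b+b^\sharp)$. It also survives averaging over the finite group, which fixes $A$ and commutes with $\delta$. We may thus assume that $b=b^\sharp$ and that $b$ is invariant.

Set $\hat m=m+b$. Expanding the associator gives
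\[
A^{\hat m}=A-\delta_mb+A^b=(A-\delta b)+(\delta b-\delta_mb)+A^b.
\]
The three terms on the right have norms at most $C\eta^{1/4}r$, $C\eta r$ and $8r^2$, respectively.
\end{proof}

Starting from $m_0=\star$, define $m_{i+1}=\hat m_i$. By induction,
\[
r(m_i)\le2^{-i}C_0\eta,\qquad\norm{m_i-\star}_\cb\le2\sum_{j<i}r(m_j)\le4C_0\eta,
\]
so that every $m_i$ is admissible and the recursion never stops. The sequence converges in the completely bounded norm. Its limit $m$ is admissible and \emph{associative}.

\begin{rems}
In \cite{Tre} the defect is squared at each step. Here it is multiplied by $C\eta^{1/4}$, because the means are always formed from the original $\Phi$. This is enough, since there are no derivatives to control. It is also the reason why the square roots of section~\ref{sec:averaging} leave no trace in Theorem~\ref{thm:main}: they affect the rate of convergence, while the total displacement is governed by $r(\star)$.

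For $\eta=0$ and $\delta c=0$, Proposition~\ref{prop:primitive} is a case of the vanishing theorem of Christensen, Effros and Sinclair \cite{CES} for completely bounded cohomology with injective coefficients. In that case one can take for $p$ the projection onto a closed invariant subspace, an object which is not stable under small errors. Lemma~\ref{lem:separation} supplies a stable replacement. The combination of transition probabilities with the minimax theorem in its proof follows the continuity theorem for Stinespring dilations in \cite{KSW}.
\end{rems}

\subsection{Convergence implies Theorem~\ref{thm:main}}

Let $B$ be the associative $*$-algebra $(\A,m)$. We need one more lemma, which will be used again in the next subsection.

\begin{lem}\label{lem:splitting}
Let $B_0\subset N_0$ be $C^*$-algebras, and let $B_0$ be represented faithfully on $L$. Let $\Psi:N_0\to B(L)$ be UCP, with $\norm{\Psi|_{B_0}-\id}_\cb\le\varepsilon$ and $\varepsilon$ small. Then there is a UCP map $\Psi_0:N_0\to B(L)$ with $\Psi_0|_{B_0}=\id$ and $\norm{\Psi_0-\Psi}_\cb\le C\varepsilon^{1/2}$.
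\end{lem}

\begin{proof}
Write $\Psi=U^*\pi(\cdot)U$. For a contraction $x$ of $B_0$,
\[
\norm{\pi(x)U-Ux}^2=\norm{\Psi(x^*x)-\Psi(x)^*x-x^*\Psi(x)+x^*x}\le3\varepsilon.
\]
By F7, applied to $\pi|_{B_0}\oplus\id$ with $U$ as an off-diagonal entry, there is $U_1$ with $\pi(x)U_1=U_1x$ for all $x\in B_0$ and $\norm{U_1-U}\le(3\varepsilon)^{1/2}$. The operator $U_1^*U_1$ commutes with $B_0$. So $U_0=U_1(U_1^*U_1)^{-1/2}$ is an intertwining isometry within $C\varepsilon^{1/2}$ of $U$. Take $\Psi_0=U_0^*\pi(\cdot)U_0$.
\end{proof}

\paragraph*{Step 1. The norm.} In this step and the third, juxtaposition denotes the product $m$. By Lemma~\ref{lem:basic} and admissibility there is $\theta=1+C\eta$ such that, on every $M_n(B)$,
\[
\norm{xy}\le\theta\norm{x}\norm{y},\qquad\norm{x^*x}\ge\theta^{-1}\norm{x}^2.
\]
Thus $M_n(B)$ is a Banach $*$-algebra for the norm $\theta\norm{\cdot}$. Let $h$ be self-adjoint. The second inequality gives $\norm{e^{ith}}^2\le\theta$ for all real $t$, so the spectrum of $h$ is real. Applying both inequalities to the powers $h^{2^k}$ gives $\theta^{-1}\norm{h}\le\varrho(h)\le\theta\norm{h}$. By F5, $\norm{x}_B=\varrho(x^*x)^{1/2}$ is a $C^*$-seminorm, and
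\[
\theta^{-1}\norm{x}\le\norm{x}_B\le\theta\norm{x}.
\]
It is therefore a complete $C^*$-norm. A $*$-algebra has at most one such norm, so these are the matrix norms of the $C^*$-algebra $B$, and \eqref{eqn:norms} holds.

\paragraph*{Step 2. Injectivity.} The inclusion $\iota:B\to B(H)$ and the map $P:B(H)\to B$ are unital and self-adjoint. Both have completely bounded norm at most $1+C\eta$, and $P\iota=\id$. Extend $\iota$ to a self-adjoint map $\iota'$ on $I(B)$ with the same norm. Then $Q=P\iota'$ is a unital self-adjoint projection of $I(B)$ onto $B$, with $\norm{Q}_\cb\le1+C\eta$.

Represent $I(B)$ faithfully on $L$. By F2 and Lemma~\ref{lem:splitting}, $Q$ is within $C\eta^{1/2}$ of a UCP map $\Psi_0:I(B)\to B(L)$ that fixes $B$. If $F$ is a UCP projection of $B(L)$ onto $I(B)$, then $F\Psi_0=\id$ by F6. Since $FQ=Q$, we get $\norm{Q-\id}\le C\eta^{1/2}<1$. An idempotent this close to the identity equals it. Hence $B=I(B)$ is injective.

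\paragraph*{Step 3. The normal case.} Now $\A$ is weak$^*$ closed and $m$ is separately weak$^*$ continuous. Let $x$ be the weak$^*$ limit of a net $x_i$ with $\norm{x_i}_B\le1$. Then $(x^*x)^k$ is an iterated weak$^*$ limit of products of $2k$ elements $x_i$, $x_i^*$. Each such product has norm at most $\theta$ in $B(H)$. Hence $\norm{(x^*x)^k}\le\theta$ for all $k$, and $\norm{x}_B\le1$. So the unit ball of $B$ is weak$^*$ closed, and $\norm{\cdot}_B$ is a dual norm for this topology. By Sakai's theorem $B$ is a von Neumann algebra with this weak$^*$ topology. \qed

\subsection{Deducing Theorems~\ref{thm:factor} and~\ref{thm:dilation}}\label{sub:deducing}

The maps $\iota:B\to N$ and $P:N\to B$ take values in injective algebras. By F2 they are within $C\eta$ of UCP maps $\Delta$ and $\Upsilon$. The estimates of Theorem~\ref{thm:factor} follow from
\[
\iota P=\Phi+O(\eta),\qquad P\iota=\id,\qquad P(\iota(x)\iota(y))=m(x,y)+O(\eta).
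\]
In the normal case $\iota$ and $P$ are normal. The singular part $\Delta_s$ of $\Delta$ is then also that of $\Delta-\iota$, so it is a completely positive map of norm $O(\eta)$. We replace $\Delta$ by $\Delta-\Delta_s+\omega(\cdot)\Delta_s(1)$, where $\omega$ is a normal state, and treat $\Upsilon$ in the same way. This proves Theorem~\ref{thm:factor}.

For Theorem~\ref{thm:dilation}, take a dilation $\Delta=U^*\tau(\cdot)U$ with $U:H\to H'$. The representation $\tau$ is faithful because $\Upsilon\Delta$ is invertible. The UCP map
\[
\Psi:B(H')\to B,\qquad\Psi(t)=\Upsilon(U^*tU),
\]
satisfies $\norm{\Psi\tau-\id}_\cb\le C\eta$. Apply Lemma~\ref{lem:splitting} to the inclusion $\tau(B)\subset B(H')$ and compose with a UCP projection onto $B$. We obtain a UCP map $F:B(H')\to B$ with $F\tau=\id$ and $\norm{F-\Psi}_\cb\le C\eta^{1/2}$. Then $E=\tau F$ is a conditional expectation onto $\tau(B)$, and for contractions $t$
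\[
U^*E(UtU^*)U=\Delta F(UtU^*)=\Delta\Upsilon(t)+O(\eta^{1/2})=\Phi(t)+O(\eta^{1/2}).
\]

If $\Phi$ is normal, we may take $\tau$ and $\Psi$ normal. The singular part of $F$ then has norm $O(\eta^{1/2})$. The normal part $F_n$ is a $B$-bimodule map, by the uniqueness in F8. So $z=F_n(1)$ is central and within $C\eta^{1/2}$ of $1$. Replacing $F$ by $z^{-1}F_n$ makes $E$ normal and preserves the estimate. By F8, $B$ is a direct sum of type I factors. \qed

\end{document}
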